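\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\R}{\mathbf R}
\newcommand{\cL}{\mathscr L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Fitt}{Fitt}

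\begin{document}

\title[Non-vanishing of $p$-adic $L$-functions]{On the non-vanishing of $p$-adic $L$-functions for elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field of any degree. Under a mild hypothesis, automatic in degree at most three, we prove that the $p$-adic $L$-functions of all non-critical refinements of $E$ are non-zero for a set of primes $p$ of density one. For these $p$, infinitely many twists of $L(E,s)$ by Dirichlet characters of $p$-power conductor are non-zero at the center. Nothing is assumed about the rank or the Tate--Shafarevich group. The proof combines a non-degeneracy theorem for tame height pairings with a comparison of anticyclotomic main conjectures over two CM fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
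\tableofcontents

\section{Introduction}

This article shows that the cyclotomic $p$-adic $L$-functions of an elliptic curve over a totally real field are, for $100\%$ of primes $p$, not the zero function. The degree of the field and the rank of the curve are arbitrary.

\subsection{The main result}

Let $F$ be a totally real field of degree $d$ and let $E_{/F}$ be a modular elliptic curve, with automorphic representation $\pi_E$. For a Dirichlet character $\chi$ we write $L(E/F,\chi,s)$ for the twist of the $L$-function of $E$ by $\chi\circ N_{F/\Q}$. Its center is $s=1$.

Let $p$ be a prime of good reduction. A refinement $\alpha=(\alpha_v)_{v\mid p}$ is a choice of a root of each Hecke polynomial above $p$. Bergdall and Hansen \cite[Theorem 1.1.2]{BH} attach $p$-adic $L$-functions to a large class of refinements. The class contains all those which are \emph{non-critical}, whatever their slope. We write $L_p(E,\alpha)$ for their function with totally positive sign. For non-critical $\alpha$ it interpolates the central values of the twists of $E$ by totally even characters of $p$-power conductor.

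The first thing to ask of such a function is that it be non-zero. For Hilbert modular forms with all weights at least three this holds, because a non-central $L$-value is interpolated. For an elliptic curve only central values are interpolated. If $L(E/F,1)=0$, which is the case of most interest, the construction does not rule out $L_p(E,\alpha)=0$ for every $p$.

\begin{defn}\label{defn:quaternionic}
We call $E_{/F}$ \emph{quaternionic} if $\Res_{F/\Q}E$ has a $\Q$-simple factor $B_0$ for which $\End_{\Q}(B_0)\otimes\Q$ is a totally definite quaternion algebra over a totally real field.
\end{defn}

Such curves are very special, and there are none when $d\le 3$ (Section \ref{subsec:hypothesis}).

\begin{thm}[Section \ref{subsec:final}]\label{thm:main}
Let $E_{/F}$ be a modular elliptic curve which has no complex multiplication and is not quaternionic. For every prime $p$ in a set of natural density one, there is an even Dirichlet character $\chi$ of conductor $p$ with the following properties.

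\medskip
\noindent\textbf{\emph{a. Non-vanishing:}} $L_p(E,\alpha)(\chi)\ne0$ for every non-critical refinement $\alpha$. In particular, $L_p(E,\alpha)$ is not identically zero.

\medskip
\noindent\textbf{\emph{b. Cyclotomic twists:}} $L(E/F,\chi\theta,1)\neq0$ for all but finitely many Dirichlet characters $\theta$ of $p$-power order and $p$-power conductor.

\medskip
\noindent Moreover, for any $h\geq1$ there are at least $h$ such characters $\chi$ for all $p$ in a set of density one.
\end{thm}

Elliptic curves over totally real fields of degree two or three are modular \cite{FLS,DNS}. The following corollary therefore includes the curves of \cite[Corollary 1.1.3]{BH}.

\begin{cor}
The conclusions of Theorem \ref{thm:main} hold for every non-CM elliptic curve over a real quadratic or totally real cubic field.
\end{cor}

We deduce Theorem \ref{thm:main} from a statement about complex $L$-values, which applies to several curves at once.

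\begin{thm}[Section \ref{subsec:density}]\label{thm:twists}
Let $\mathscr E$ be a finite set of modular, non-CM, non-quaternionic elliptic curves over totally real fields, and let $h\ge1$. For all $p$ in a set of natural density one, there are at least $h$ odd primes $\ell\mid p-1$ such that
\[
L(E/F,\chi,1)\neq0
\]
for every $E_{/F}$ in $\mathscr E$ and every non-trivial character $\chi$ modulo $p$ of $\ell$-power order.
\end{thm}

These results fall short of the full expectation, which is that $L_p(E,\alpha)$ is non-zero for every $p$ and on every component of the correct sign. We say nothing about an individual $p$, about the component through the trivial character, or about critical refinements.

\subsection{Why the case $F=\Q$ is different}

For $F=\Q$, Rohrlich \cite{Roh84} proved that $L(E,\chi,1)\ne0$ for all but finitely many $\chi$ of $p$-power conductor. He averages over Galois conjugates, so about $p^n$ values are averaged, each of conductor about $p^{2n}$.

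For general $F$ the conductor grows to about $p^{2nd}$. The family does not grow with it, because the global units leave only about $p^n$ ray class characters modulo $p^n$ (granting Leopoldt's conjecture). We are then dealing with Dirichlet twists of an $L$-function of degree $2d$ over $\Q$. The non-vanishing of such twists is known analytically in degree four, by Radziwi\l\l\ and Yang \cite{RY}, and their argument averages over composite moduli. Our argument uses no moments of $L$-functions.

\subsection{The method}

We work at an auxiliary prime $\ell$ dividing $p-1$, and over an auxiliary CM extension $K/F$. There are two steps.

The first step shows that the $\ell$-adic Selmer group of $E_{/K}$, twisted by a character modulo $p$ of $\ell$-power order, is usually finite. This holds as soon as a tame height pairing on the mod $\ell$ Selmer group is non-degenerate. We express that pairing as a function of the Frobenius at $p$ in a fixed Heisenberg extension. A commutator calculation then shows that it degenerates for a proportion $O(1/\ell)$ of the primes $p\equiv1\bmod\ell$ (Theorem \ref{thm:selmer}). The bound does not depend on the dimension of the Selmer group. This matters, since we have no control of that dimension as $\ell$ varies.

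The second step passes from Selmer groups to $L$-values (Theorem \ref{thm:converse}). The twists are not self-dual, but their product over all characters modulo $p$ of $\ell$-power order is the self-dual $L$-function of $E$ over a larger CM field $K'$. Over $K'$, Wan's Eisenstein congruences \cite{Wan} bound the order of vanishing of an anticyclotomic $\ell$-adic $L$-function from above. Over $K$, the Euler system of Bertolini and Darmon bounds the order of vanishing of the untwisted factor from below. If the twisted Selmer groups are finite, then the two bounds are equal, and no twisted factor can vanish.

Finally we vary $\ell$ in a set of positive density. Since $\sum1/\ell$ diverges, almost every $p-1$ has many such divisors. Since $\sum1/\ell^2$ converges, the exceptions in the first step are negligible.

\subsection{The quaternionic hypothesis}\label{subsec:hypothesis}

A non-CM curve $E_{/F}$ is not quaternionic in each of the following cases.
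\begin{enumerate}
\item $d\le3$. Indeed, the division algebra $\End_\Q(B_0)\otimes\Q$ acts on the Lie algebra of $B_0$, a $\Q$-vector space of dimension at most $d$.
\item The $d$ conjugates of $E$ are pairwise non-isogenous over $\overline\Q$. Then the endomorphism ring of $\Res_{F/\Q}E$ is commutative. This is the generic case.
\item $E$ is defined over $\Q$, and the permutation representation $\Ind_F^\Q\mathbf 1$ has no irreducible symplectic constituent. The endomorphism algebra of $\Res_{F/\Q}E$ is then that of the permutation representation. For example, $F$ could be abelian or have Galois closure with group $S_d$.
\end{enumerate}
The hypothesis is used only in Proposition \ref{prop:large}(2). Without it, part of the height pairing is alternating, and so could be degenerate for reasons of parity.

\subsection{Comparison with earlier work}

Rohrlich \cite{Roh89} and Friedberg and Hoffstein \cite{FH} produce non-vanishing twists over any number field. Their characters are Hecke characters whose conductors are not confined to the primes above one $p$, so they do not give values of a $p$-adic $L$-function. Simultaneous non-vanishing at prime moduli is proved for two modular forms over $\Q$ in \cite{BFKMMS}. The horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN} also use characters of prime power order and tame conductor, in order to propagate non-vanishing from one twist to many; see also \cite{FN}. We are not aware of an earlier result which gives $L_p(E,\alpha)\neq0$ for even one $p$ when $d$ and the rank are arbitrary.

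On the algebraic side, Mazur and Rubin \cite{MR} construct cyclic extensions without rank growth by using several ramified primes to cut down a Selmer group. We have only one ramified prime, so we use the height pairing instead. That pairing is due to Mazur and Tate \cite{MT}. Its interpretation as an obstruction to deforming Selmer classes is well known; see \cite{BD94} and \cite[Chapter 11]{Nek}.

The idea of applying Wan's divisibility after a base change, and then isolating a factor with an Euler system, comes from Wan \cite{Wan} and from Burungale, Castella and Skinner \cite{BCS}. The two divisibilities we quote are combined over a single field by Lv and Xie \cite{LX}. For real quadratic $F$, Loeffler and Zerbes \cite{LZ} prove cases of the cyclotomic main conjecture and of the implication from non-zero $L$-values to finite Selmer groups. We need the opposite implication.

\subsection{Organization}

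Section \ref{sec:aux} selects the auxiliary primes, and Section \ref{sec:selmer} sets up the Selmer groups. The two steps above occupy Sections \ref{sec:heights} and \ref{sec:converse}. Theorems \ref{thm:main} and \ref{thm:twists} are proved in Section \ref{sec:final}.

\subsection{Notations}

Densities of sets of primes are natural densities. For a number field $L$ we write $G_L$ for its absolute Galois group and $D_L$ for its discriminant. If $\Sigma$ is a finite set of places of $\Q$, then $G_{L,\Sigma}$ is the Galois group of the maximal extension of $L$ unramified outside $\Sigma$. The residue field at a finite place $v$ has $q_v$ elements. We write the group $\mu_\ell$ additively, and $(-)^\vee$ is the Pontryagin dual. For each prime $\ell$ we fix an isomorphism $\mathbf C\simeq\overline\Q_\ell$ and use it without comment.

\section{Auxiliary primes}\label{sec:aux}

In this section we choose the primes $\ell$ and record what we need about mod $\ell$ Galois representations.

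\subsection{The setting}\label{subsec:setting}

The following data are fixed until the end of Section \ref{sec:converse}.
\begin{itemize}
\item $F$ is a totally real field of \emph{even} degree.
\item $E_{/F}$ is a modular, non-CM, non-quaternionic elliptic curve of conductor $\mathfrak n$.
\item $k$ is an imaginary quadratic field in which every prime dividing $2D_FN_{F/\Q}(\mathfrak n)$ splits.
\end{itemize}
Put $K=Fk$ and $B=\Res_{K/\Q}E$, with its natural principal polarization. The variety $B$ is isogenous to the product of $\Res_{F/\Q}E$ and its twist by $k$. A quadratic twist does not change an endomorphism algebra. So no simple factor of $B$ has a totally definite quaternion algebra as its endomorphism algebra.

Let $E_1,\dots,E_m$ be conjugates of $E$ which represent the $\overline\Q$-isogeny classes of all its conjugates. Each is defined over a real field. Let $\widetilde K\supset K$ be a finite Galois extension of $\Q$ over which all isogenies between conjugates are defined.

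\subsection{Good primes}

For a prime $\ell$ we write $M=B[\ell]=\Ind_K^\Q E[\ell]$ and $\Pi=\prod_{i=1}^m\SL(E_i[\ell])$.

\begin{prop}\label{prop:large}
The following hold for every sufficiently large prime $\ell$ which splits completely in $\widetilde K$ and in the center of $\End_\Q(B)\otimes\Q$.
\begin{enumerate}
\item The $G_{\widetilde K}$-module $M$ is a direct sum of copies of the $E_i[\ell]$, and $\Gal(\widetilde K(M)/\widetilde K(\mu_\ell))=\Pi$.
\item The $G_\Q$-module $M$ is semisimple. No irreducible submodule $N\subset M$ carries a non-zero symmetric $G_\Q$-equivariant pairing $N\times N\to\mu_\ell$.
\item $H^0(\Q_v,M)=0$ for every prime $v$ dividing $D_KN_{F/\Q}(\mathfrak n)$.
\item If $v\mid\mathfrak n$, then $\ell\nmid q_v(q_v^2-1)$. If moreover $v(j_E)<0$, then $\ell\nmid v(j_E)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the open image theorem for a product of non-isogenous non-CM curves \cite{Ser72,MW}. Part (3) holds because $B(\Q_v)$ has finite torsion. Part (4) is clear.

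For (2), put $\mathcal O=\End_\Q(B)$. For large $\ell$ the module $M$ is semisimple and $\End_{G_\Q}(M)=\mathcal O/\ell$ \cite{Fal,Zar}. As $\ell$ is large and split in the center, $\mathcal O\otimes\Z_\ell$ is a product of matrix algebras over $\Z_\ell$. Thus $M=\bigoplus N\otimes U_N$, where the $N$ are absolutely irreducible and pairwise non-isomorphic, and $\mathcal O/\ell=\prod\End(U_N)$.

Suppose that $N$ has a non-zero symmetric pairing, and put $r=\dim U_N$. The Weil pairing is then non-degenerate on $N\otimes U_N$. It is the tensor product of the given pairing with an alternating form on $U_N$. So the Rosati involution preserves $\End(U_N)$, and its fixed space there has dimension $r(r-1)/2$.

Let $D$ be the simple factor of $\mathcal O\otimes\Q$ giving rise to $\End(U_N)$, and let $Z$ be its center. If $Z$ is a CM field, then the involution acts on it by complex conjugation. This fixes no prime above the split prime $\ell$, so $\End(U_N)$ is not preserved. If $Z$ is totally real, then $D\otimes_Z\R\simeq M_r(\R)$ at each real place, by Albert's classification and Section \ref{subsec:setting}. A positive involution of $M_r(\R)$ has a fixed space of dimension $r(r+1)/2$. Since $\ell$ is odd, the fixed space in $\End(U_N)$ has this dimension too. Both cases are contradictions.
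\end{proof}

\begin{defn}
A prime $\ell\geq11$ is \emph{good} for $(E,k)$ if it splits as in Proposition \ref{prop:large}, satisfies (1)--(4) there, and $a_v(E)\not\equiv0,\pm1\bmod\ell$ for all places $v\mid\ell$ of $F$.
\end{defn}

\begin{lem}\label{lem:good}
Up to a set of density zero, the good primes are the primes which split completely in a certain number field.
\end{lem}

\begin{proof}
If $v\mid\ell$ has degree one and $\ell\geq11$, then the Hasse bound turns the last condition into $a_v(E)\notin\{0,\pm1\}$. As $E$ is non-CM, this fails for a set of $v$ of density zero \cite{Ser81}.
\end{proof}

At a good $\ell$ the curve $E$ is ordinary. Its unit roots $\alpha_v$ are not congruent to $1$, and this remains so over any Galois extension of $\ell$-power degree. Note also that $\Pi$ contains an element acting on $M$ as $-1$.

\subsection{Frobenius elements}

Put $n=12[\widetilde K:\Q]$. For good $\ell$, we call $\gamma\in\Gal(\widetilde K(M)/\Q)$ \emph{degenerate} if $\gamma^n$, which fixes $\widetilde K$, has a repeated eigenvalue on some $E_i[\ell]$.

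\begin{lem}\label{lem:degenerate}
In each coset of $\Pi$, the proportion of degenerate elements is at most $2mn/(\ell-1)$.
\end{lem}

\begin{proof}
Fix $\gamma$ and $i$. Conjugation by $\gamma$ permutes the quasi-simple factors of $\Pi$. Let $e$ be the length of the cycle containing the $i$-th factor; it divides $n$. For $g\in\Pi$ we have $(\gamma g)^e=\gamma^eg'$, where
\[
g'=(\gamma^{1-e}g\gamma^{e-1})\cdots(\gamma^{-1}g\gamma)g .
\]
If $g$ is uniformly distributed, then the $i$-th component $g_i'$ is a product of $e$ independent uniform elements. So it is uniform in $\SL(E_i[\ell])$.

The automorphism group of $\SL_2(\F_\ell)$ is $\PGL_2(\F_\ell)$. Hence $\gamma^e$ acts on the $i$-th factor as conjugation by some $u\in\GL(E_i[\ell])$, and $(\gamma g)^n$ acts on $E_i[\ell]$ by a scalar multiple of $(ug_i')^{n/e}$. If this has a repeated eigenvalue, then the ratio of the eigenvalues of $ug_i'$ is an $n$-th root of unity. The determinant of $ug_i'$ is fixed, so its trace takes one of at most $2n$ values. Among the $\ell^3-\ell$ matrices of a given non-zero determinant, at most $\ell^2+\ell$ have a given trace. Summing over $i$ gives the bound.
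\end{proof}

\begin{cor}\label{cor:frobenius}
\leavevmode
\begin{enumerate}
\item For good $\ell$, the proportion of elements of $G_{\Q(\mu_\ell)}$ having the eigenvalue $1$ on $M$ is at most $2mn/(\ell-1)$.
\item For a set of primes $p$ of density one, $E$ has good ordinary reduction at every $v\mid p$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\gamma$ is as in (1), then $\gamma^n$ has the eigenvalue $1$ and determinant $1$ on some $E_i[\ell]$. So $\gamma$ is degenerate.

For (2), let $p$ be a large prime such that $E$ is supersingular at some $v\mid p$. The ratio of the Frobenius eigenvalues of a supersingular curve is a root of unity of order dividing $12$. So the Frobenius elements at $p$ are degenerate for every good $\ell\ne p$. Apply Chebotarev's theorem and let $\ell$ grow.
\end{proof}

\section{Selmer groups}\label{sec:selmer}

From now until the end of Section \ref{sec:converse}, $\ell$ is a good prime. Let $\Sigma_0$ consist of $\infty$, $\ell$ and the primes dividing $D_KN_{F/\Q}(\mathfrak n)$. Let $\Sigma\supset\Sigma_0$ be a finite set.

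\subsection{Control}

Let $L$ be a number field. Let $A$ be a discrete $\ell$-primary $G_{L,\Sigma}$-module, with a $G_{L_w}$-submodule $A_w^+$ for each $w\mid\ell$. We define
\[
\Sel_\Sigma(L,A)=\ker\Bigl(H^1(G_{L,\Sigma},A)\to\bigoplus_{w\mid\ell}H^1(L_w,A/A_w^+)\Bigr).
\]
These groups are compatible with induction, by Shapiro's lemma. Below, $A_w^+$ always comes from the ordinary filtration.

\begin{lem}\label{lem:control}
Let $(R,\mathfrak m)$ be a complete noetherian local ring with finite residue field. Suppose that $A$ and the $A/A_w^+$ are cofree $R$-modules of finite corank, with $R$-linear Galois actions. Suppose that the trivial representation is not a subquotient of the $G_{L,\Sigma}$-module $A[\mathfrak m]$, nor of any of the $G_{L_w}$-modules $(A/A_w^+)[\mathfrak m]$. Then, for every ideal $\mathfrak a\subset R$,
\[
\Sel_\Sigma(L,A[\mathfrak a])=\Sel_\Sigma(L,A)[\mathfrak a].
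\]
The Selmer group is unchanged if $G_{L_w}$ is replaced by its inertia group in the definition.
\end{lem}

\begin{proof}
Generators of $\mathfrak a$ give an exact sequence $0\to A[\mathfrak a]\to A\to A^t$. No subquotient of $A^t$ has non-zero invariants, so $H^1(G_{L,\Sigma},A[\mathfrak a])=H^1(G_{L,\Sigma},A)[\mathfrak a]$. The same argument applies to each $A/A_w^+$, which gives the first claim. For the second, the unramified classes in $H^1(L_w,A/A_w^+)$ form a group isomorphic to a subquotient of $A/A_w^+$ with trivial action. This group is zero.
\end{proof}

Given such an $R$ and a character $G_{K,\Sigma}\to1+\mathfrak m$, we write
\[
X(R)=\Sel_\Sigma(K,T_\ell E\otimes R^\vee)^\vee .
\]
It is a finitely generated $R$-module. Lemma \ref{lem:control} applies because $\ell$ is good, so $X(R/\mathfrak a)=X(R)/\mathfrak aX(R)$. If $\chi$ is a Dirichlet character of $\ell$-power order unramified outside $\Sigma$, we write $X(\chi)$ for the module attached to $R=\Z_\ell[\chi]$ and the character $\chi$.

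\subsection{Residual Selmer groups}

Let $M^+\subset M$ be the ordinary filtration at $\ell$. Inertia acts on $M^+$ by the mod $\ell$ cyclotomic character, and trivially on $M/M^+$. So every endomorphism of $M$ preserves $M^+$.

Let $N\subset M$ be irreducible, and put $N^+=N\cap M^+$ and $S(N)=\Sel_{\Sigma_0}(\Q,N)$. The dual $N^*=\Hom(N,\mu_\ell)$ is again isomorphic to a submodule of $M$, and $(N^*)^+$ is the annihilator of $N^+$. If $v\neq\ell$ is a prime with $H^0(\Q_v,M)=0$, then local duality and the Euler characteristic formula give
\begin{equation}\label{eqn:acyclic}
H^i(\Q_v,N)=0\quad\text{for all }i.
\end{equation}
This applies to every prime $v\ne\ell$ in $\Sigma_0$.

\begin{lem}\label{lem:equal}
$\dim S(N)=\dim S(N^*)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:large}(1) we have $N\simeq\bigoplus_iE_i[\ell]\otimes\Hom_{G_{\widetilde K}}(E_i[\ell],N)$. Inertia at $\ell$ lies in $G_{\widetilde K}$, so $\dim N^+=\frac12\dim N$. The isomorphism also respects complex conjugation, since each $E_i$ is defined over a real field. So $\dim H^0(\R,N)=\frac12\dim N$.

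The $G_{\Q_\ell}$-modules $N^+$ and $N/N^+$ have no invariants, and the same is true for $N^*$. Hence $H^0(\Q_\ell,N)=0$, and the local condition at $\ell$ is $H^1(\Q_\ell,N^+)$, of dimension $\frac12\dim N$. Its annihilator is $H^1(\Q_\ell,(N^*)^+)$. In the formula of Greenberg and Wiles \cite[Theorem 8.7.9]{NSW}, the terms at $\ell$ and $\infty$ therefore cancel. All the other terms vanish.
\end{proof}

\section{Tame heights}\label{sec:heights}

The goal of this section is to show that $X(\chi)$ is finite for most prime conductors. We use inhomogeneous cochains, and write $\langle-,-\rangle$ for the pairing $N\times N^*\to\mu_\ell$.

\subsection{A pairing attached to a Galois element}

Fix an irreducible $N\subset M$. Choose cocycles representing bases of $S(N)$ and $S(N^*)$. After changing them by coboundaries, we may assume that on a fixed decomposition group $G_{\Q_\ell}$ they take values in $N^+$ and $(N^*)^+$. By linearity, all $x\in S(N)$ and $y\in S(N^*)$ are now cocycles.

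The cochain $x\cup y$ is zero on $G_{\Q_\ell}$. It is a coboundary at the other places in $\Sigma_0$, by \eqref{eqn:acyclic} and because $\ell$ is odd. Since $\Q$ has class number one, $H^2(G_{\Q,\Sigma_0},\mu_\ell)$ injects into the sum of the local groups at $\Sigma_0$. So there is a cochain $z=z_{x,y}\colon G_{\Q,\Sigma_0}\to\mu_\ell$ with $dz=-x\cup y$. Explicitly,
\begin{equation}\label{eqn:heisenberg}
z(gg')=z(g)+gz(g')+\langle x(g),gy(g')\rangle .
\end{equation}

We attach local cocycles $z_v$ to $z$. At $\ell$, let $z_\ell$ be the restriction of $z$ to $G_{\Q_\ell}$. At a prime $v$ where \eqref{eqn:acyclic} holds, there is a unique $m_v\in N$ with $x=dm_v$ on $G_{\Q_v}$, and we put
\[
z_v=z+m_v\cup y .
\]
Each $z_v$ has a class in $H^1(\Q_v,\mu_\ell)=\Q_v^\times/(\Q_v^\times)^\ell$. We add to $z$ the Kummer cocycle of a suitable product of primes in $\Sigma_0$, so that
\begin{equation}\label{eqn:normalize}
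\text{the class of $z_v$ is represented by a unit, for every prime $v\in\Sigma_0$.}
\end{equation}
We make these choices for pairs of basis vectors and extend $z_{x,y}$ bilinearly.

\begin{defn}
Suppose that $\gamma\in G_{\Q,\Sigma_0}$ fixes $\mu_\ell$ and that $\gamma-1$ is invertible on $M$. The pairing $h_\gamma\colon S(N)\times S(N^*)\to\mu_\ell$ is
\[
h_\gamma(x,y)=z_{x,y}(\gamma)+\langle(\gamma-1)^{-1}x(\gamma),y(\gamma)\rangle .
\]
\end{defn}

Fix a decomposition of $M$ into irreducible submodules, and make the choices above for each summand. We call $\gamma$ \emph{regular} if it fixes $\mu_\ell$, if $\gamma-1$ is invertible on $M$, and if $h_\gamma$ has zero left kernel for each summand. This is a locally constant condition on $\gamma$.

\subsection{Reciprocity}

\begin{prop}\label{prop:reciprocity}
Let $p\notin\Sigma_0$ be a prime and put $\Sigma=\Sigma_0\cup\{p\}$. Suppose that some Frobenius element $\varphi\in G_{\Q,\Sigma_0}$ at $p$ is regular. Then $X(\chi)$ is finite for every non-trivial character $\chi$ modulo $p$ of $\ell$-power order.
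\end{prop}

\begin{proof}
We use the decomposition group at $p$ which contains $\varphi$. Note that $p\equiv1\bmod\ell$ and that \eqref{eqn:acyclic} holds at $p$.

Let $\varpi$ be a uniformizer of $\Z_\ell[\chi]$. Then $\Z_\ell[\chi]/\varpi^2=\F_\ell[\varepsilon]$ with $\varepsilon^2=0$. The reduction of $\chi^{-1}$ is $1+\varepsilon a$, where $a\colon G_\Q\to\F_\ell$ is a homomorphism ramified exactly at $p$. Write $M_a=M\otimes\F_\ell[\varepsilon]$, with the action twisted by $1+\varepsilon a$, and similarly $N_a$.

Put $Y=X(\chi)^\vee$. By Shapiro's lemma and Lemma \ref{lem:control}, the map $\varpi\colon Y[\varpi^2]\to Y[\varpi]$ is the reduction map
\begin{equation}\label{eqn:reduction}
\Sel_\Sigma(\Q,M_a)\longrightarrow\Sel_\Sigma(\Q,M).
\end{equation}
If this map is zero, then $Y=Y[\varpi]$ is finite. The map is a direct sum over the summands $N$, and $\Sel_\Sigma(\Q,N)=S(N)$ by \eqref{eqn:acyclic} at $p$. So it suffices to show that if $x\in S(N)$ lifts to $\Sel_\Sigma(\Q,N_a)$, then $h_\varphi(x,y)=0$ for all $y$.

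Choose a cocycle for the lift which takes values in $N^+\otimes\F_\ell[\varepsilon]$ on $G_{\Q_\ell}$. Its reduction differs from the cocycle $x$ by the coboundary of some element of $N$. That element lies in $N^+$, because $H^0(\Q_\ell,N/N^+)=0$. So we may assume that the lift is $x+\varepsilon x_1$, with $x_1(G_{\Q_\ell})\subset N^+$. The cocycle condition reads $dx_1=-a\cup x$. With $z=z_{x,y}$, consider the $2$-cochain
\[
u=x_1\cup y+a\cup z
\]
on $G_{\Q,\Sigma}$. It is a cocycle, since $du=-a\cup x\cup y+a\cup x\cup y=0$.

We claim that $u$ is cohomologous to $a\cup z_v$ at every prime $v\in\Sigma$. At $\ell$ this holds because $x_1\cup y$ vanishes on $G_{\Q_\ell}$. At $v\neq\ell$ we write
\[
u=(x_1-a\cup m_v)\cup y+a\cup z_v .
\]
The cochain $x_1-a\cup m_v$ is a local cocycle, and hence a coboundary by \eqref{eqn:acyclic}. This proves the claim.

For a prime $v\in\Sigma_0$ the character $a$ is unramified, so $\inv_v(a\cup z_v)=0$ by \eqref{eqn:normalize}. The invariants of $u$ sum to zero, and therefore $\inv_p(a\cup z_p)=0$. Now $z_p$ is an unramified homomorphism $G_{\Q_p}\to\mu_\ell$, while $a$ is ramified at $p$. Local duality forces $z_p=0$. Finally $m_p=(\varphi-1)^{-1}x(\varphi)$, so $h_\varphi(x,y)=z_p(\varphi)=0$.
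\end{proof}

\subsection{Most elements are regular}

Let $H\subset G_{\Q,\Sigma_0}$ be the kernel of the action on $M$; it fixes $\mu_\ell$. Let $H'$ be the closure of its commutator subgroup. The cocycles $x$ and $y$ are homomorphisms on $H$, so they vanish on $H'$. By \eqref{eqn:heisenberg}, $z_{x,y}$ is a homomorphism on $H'$, and
\begin{equation}\label{eqn:translate}
h_{\gamma\nu}(x,y)=h_\gamma(x,y)+z_{x,y}(\nu)\qquad(\nu\in H').
\end{equation}

\begin{lem}\label{lem:onto}
If $x\in S(N)$ is non-zero, then the homomorphism $H'\to\Hom(S(N^*),\mu_\ell)$ given by $\nu\mapsto z_{x,-}(\nu)$ is surjective.
\end{lem}

\begin{proof}
Otherwise there is a non-zero $y$ such that $z_{x,y}$ vanishes on $H'$. Applying \eqref{eqn:heisenberg} to a commutator, we find
\begin{equation}\label{eqn:commutator}
\langle x(g),y(g')\rangle=\langle x(g'),y(g)\rangle\qquad(g,g'\in H).
\end{equation}
The group $\Gal(\Q(M)/\Q)$ contains the scalar $-1$, so its cohomology with coefficients in $N$ or $N^*$ vanishes. Thus $x$ and $y$ are non-zero on $H$. The image of $(x,y)\colon H\to N\oplus N^*$ is then a $G_\Q$-submodule which surjects onto both irreducible factors. It is either everything, or the graph of an isomorphism $j\colon N\to N^*$.

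The first case contradicts \eqref{eqn:commutator}. In the second, \eqref{eqn:commutator} says that the pairing $\langle-,j(-)\rangle$ on $N$ is symmetric. This contradicts Proposition \ref{prop:large}(2).
\end{proof}

\begin{thm}\label{thm:selmer}
There is a constant $C=C(E,k)$ with the following property. For every good $\ell$, the primes $p\equiv1\bmod\ell$ such that $X(\chi)$ is infinite for some non-trivial $\chi$ modulo $p$ of $\ell$-power order have upper density at most $C/\ell^2$. Here $\Sigma=\Sigma_0\cup\{p\}$.
\end{thm}

\begin{proof}
Suppose that $\gamma$ fixes $\mu_\ell$ and that $\gamma-1$ is invertible on $M$. Let $N$ be a summand, and put $r=\dim S(N)=\dim S(N^*)$ (Lemma \ref{lem:equal}). Fix a non-zero $x\in S(N)$. By \eqref{eqn:translate} and Lemma \ref{lem:onto}, the proportion of $\nu\in H'$ with $h_{\gamma\nu}(x,-)=0$ is exactly $\ell^{-r}$. There are fewer than $\ell^r/(\ell-1)$ lines in $S(N)$. So $h_{\gamma\nu}$ has a non-zero left kernel for a proportion less than $1/(\ell-1)$ of the $\nu$, whatever the value of $r$.

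There are at most $[K:\Q]$ summands $N$. By Corollary \ref{cor:frobenius}(1), the elements of $G_{\Q,\Sigma_0}$ which fix $\mu_\ell$ but are not regular thus have Haar measure at most
\[
\frac{2mn+[K:\Q]}{(\ell-1)^2}.
\]
If $p\notin\Sigma_0$ is as in the statement, then by Proposition \ref{prop:reciprocity} its whole Frobenius class lies in this open and closed set. Chebotarev's theorem completes the proof.
\end{proof}

\section{From Selmer groups to $L$-values}\label{sec:converse}

Throughout this section, $p\equiv1\bmod\ell$ is a prime outside $\Sigma_0$ which splits in $k$, and $\Sigma=\Sigma_0\cup\{p\}$. Let $P$ be the largest subfield of $\Q(\mu_p)$ of $\ell$-power degree. It is totally real. Put $F'=FP$, $K'=KP$ and $G=\Gal(K'/K)=\Gal(P/\Q)$. The curve $E_{/F'}$ is modular by cyclic base change.

\subsection{Anticyclotomic $\ell$-adic $L$-functions}

Fix a prime $\mathfrak l\mid\ell$ of $F$. It has degree one, so the ring class fields of $K$ of $\mathfrak l$-power conductor contain a unique $\Z_\ell$-extension $K_\infty$. Put $\Gamma=\Gal(K_\infty/K)$. Since $K'/K$ is totally ramified above $p$, we also have $\Gamma=\Gal(K'K_\infty/K')$.

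Write $\Lambda=\Z_\ell[[\Gamma]]=\Z_\ell[[T]]$, where $T=0$ is the trivial character. For $f\in\Lambda\otimes\overline\Q_\ell$, let $\ord f$ be its order of vanishing at $T=0$. For a finitely generated $\Lambda$-module $X$, let $\len X$ be the length of its localization at the prime $(T)$. Either may be infinite.

Let $L$ be $K$ or $K'$. Let $\chi$ be a character of $G$, taken to be trivial if $L=K'$. Let $\psi$ be a finite order character of $\Gamma$, viewed as a Hecke character of $L$. A place $v\mid\ell$ of the maximal totally real subfield of $L$ splits in $L$. With $\alpha_v$ the unit root at $v$, we put
\[
e_v(\chi\psi)=\begin{cases}
\prod_{w\mid v}\bigl(1-\alpha_v^{-1}(\chi\psi)(w)\bigr)\bigl(1-\alpha_v^{-1}(\chi\psi)(w)^{-1}\bigr)&\text{if $\psi$ is unramified above $v$,}\\[2pt]
\bigl(q_v\,\chi(v)^{-2}\alpha_v^{-2}\bigr)^c&\text{if $\psi$ has conductor $v^c$ there, $c>0$.}
\end{cases}
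\]
This is the usual ordinary interpolation factor. The Gauss sums at the two places above $v$ have been multiplied together to give $q_v^c$.

\begin{defn}
An element $\cL\in\Lambda\otimes\overline\Q_\ell$ \emph{interpolates} $(L,\chi)$ if there is a unit $u$ of $\Lambda\otimes\overline\Q_\ell$ such that, for all finite order $\psi$,
\[
\cL(\psi)=u(\psi)\prod_{v\mid\ell}e_v(\chi\psi)\cdot L(E/L,\chi\psi,1).
\]
\end{defn}

The unit absorbs the period and the values of $\psi$ at fixed ideals, in which the normalizations of our references differ.

For each $\chi$, the twist by $\chi$ of the base change of $\pi_E$ to $K$ is a cuspidal representation of weight two, ordinary at $\ell$. Its $\ell$-adic $L$-function is a bounded measure \cite{Har,Dep}. Restricting to characters of $\Gamma$ gives an element $\cL_\chi$ which interpolates $(K,\chi)$.

\begin{lem}\label{lem:factor}
If $\cL'$ interpolates $(K',1)$, then $\ord\cL'=\sum_{\chi}\ord\cL_\chi$, where $\chi$ runs over all characters of $G$.
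\end{lem}

\begin{proof}
We have $L(E/K',\psi,1)=\prod_\chi L(E/K,\chi\psi,1)$. Let $f$ be the order of the Frobenius at $\ell$ in $G$. Each $v\mid\ell$ in $F$ has $|G|/f$ places $v'$ of $F'$ above it, with $q_{v'}=q_v^f$ and $\alpha_{v'}=\alpha_v^f$. The conductor exponent of $\psi$ does not change. We have
\[
\prod_\chi(1-\chi(v)t)=(1-t^f)^{|G|/f}\qquad\text{and}\qquad\prod_\chi\chi(v)=1,
\]
the second identity because $|G|$ is odd. Hence $\prod_\chi e_v(\chi\psi)=\prod_{v'\mid v}e_{v'}(\psi)$. So $\cL'$ agrees with a unit multiple of $\prod_\chi\cL_\chi$ at every finite order $\psi$. These values determine an element of $\Lambda\otimes\overline\Q_\ell$.
\end{proof}

\subsection{Two divisibilities}

We quote the two results we need, in the case where every prime of the level splits in the CM field.

The first extends the work of Bertolini and Darmon \cite{BD05} to totally real fields. It is due to Longo \cite{Lon} and Wang \cite[Theorem 1]{Wang} under a form of Ihara's lemma, an assumption removed by Xie \cite{Xie}. The theta element and its interpolation formula are in \cite{Hung}, and its non-vanishing is due to Cornut and Vatsal \cite{CV} and Hung \cite{Hung}.

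\begin{thm}\label{thm:euler}
Let $K/F$ be a CM extension with $[F:\Q]$ even, and let $E_{/F}$ be a modular elliptic curve of conductor $\mathfrak n$. Let $\ell\ge11$ be prime to $\mathfrak n$ and split completely in $K$. Assume that:
\begin{enumerate}
\item every prime dividing $\mathfrak n$ splits in $K$;
\item the image of $G_K$ on $E[\ell]$ contains $\SL_2(\F_\ell)$, and the prime-to-$\ell$ conductor of $E[\ell]$ is $\mathfrak n$;
\item $a_v(E)\not\equiv0,\pm1\bmod\ell$ for all $v\mid\ell$.
\end{enumerate}
Then there is a non-zero $\Theta\in\Lambda$ such that $\Theta^2$ interpolates $(K,1)$, and the characteristic ideal of the dual of the ordinary Selmer group of $E$ over $K_\infty$ divides $\Theta^2$.
\end{thm}

The references omit the factors $e_v$ for $v\ne\mathfrak l$. These are values of units of $\Lambda$, since $\alpha_v\not\equiv1$. The Selmer group in the theorem consists of the classes which are ordinary above $\ell$ and locally trivial elsewhere.

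\begin{cor}\label{cor:lower}
$\len X(\Lambda)\le\ord\cL_1<\infty$.
\end{cor}

\begin{proof}
The hypotheses of Theorem \ref{thm:euler} hold because $\ell$ is good; for the conductor we use Proposition \ref{prop:large}(4). Also $\ord\cL_1=\ord\Theta^2$, as both interpolate $(K,1)$.

It remains to compare the Selmer groups. Let $w\nmid\ell$ be a finite place of $K$. Outside $\Sigma$, unramified classes in $H^1(K_w,T_\ell E\otimes\Lambda^\vee)$ are trivial, because $\mathrm{Frob}_w-1$ is surjective on the coefficients. For $w$ above $\Sigma$, the dual of this $H^1$ is $H^1(K_w,T_\ell E\otimes\Lambda)$. All the groups $H^i(K_w,V_\ell E)$ vanish, so this module has zero localization at $(T)$ by Nakayama's lemma. Thus the conditions away from $\ell$ do not affect $\len$.
\end{proof}

The second result is \cite[Theorem 3]{Wan}. For its hypotheses and its normalization in weight two, see also \cite[Sections 2 and 3]{BCS}.

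\begin{thm}[Wan]\label{thm:wan}
Let $K'/F'$ be a CM extension with $[F':\Q]$ even. Let $g$ be a Hilbert newform over $F'$ of parallel weight two, trivial character and level $\mathfrak n'$. Let $\ell\ge7$ be an ordinary prime for $g$ which is prime to $\mathfrak n'D_{F'}$, and let $\overline\rho$ be the residual representation. Assume that:
\begin{enumerate}
\item every prime dividing $\ell\mathfrak n'D_{F'}$ splits in $K'$, and $K'/F'$ is ramified at some finite prime;
\item $\overline\rho$ is absolutely irreducible on $G_{K'(\mu_\ell)}$;
\item $\overline\rho$ has a minimal modular lift, and $q_v\not\equiv-1\bmod\ell$ for all $v\mid\mathfrak n'$.
\end{enumerate}
Let $\mathbf I$ be the normal coefficient ring of the parallel weight Hida family through $g$. Let $\Gamma_{K'}$ be the Galois group of the compositum of the cyclotomic and anticyclotomic $\Z_\ell$-extensions of $K'$. Let $\Sigma$ contain the primes dividing $\ell\mathfrak n'D_{K'}$.

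Then the characteristic ideal over $\mathbf I[[\Gamma_{K'}]]$ of the dual $\mathbf X^\Sigma$ of the $\Sigma$-imprimitive ordinary Selmer group is contained in $(\mathbf L^\Sigma)$. Here $\mathbf L^\Sigma\in\mathbf I[[\Gamma_{K'}]]$ is the $\ell$-adic $L$-function whose specialization at $g$ interpolates the central values of the finite order twists of $g$ over $K'$, with the Euler factors at $\Sigma-\{\ell\}$ removed.
\end{thm}

As usual, the characteristic ideal of a non-torsion module is zero.

\begin{cor}\label{cor:upper}
If $\len X(\Lambda[G])$ is finite, then $\sum_\chi\ord\cL_\chi\le\len X(\Lambda[G])$.
\end{cor}

\begin{proof}
We apply Theorem \ref{thm:wan} to the newform of $E_{/F'}$. The primes ramified in $F'$ divide $pD_F$, and so they split in $k$. The extension $K'/F'$ is ramified above the primes dividing $D_k$. This gives (1). The group $\SL_2(\F_\ell)$ is perfect and $K'(\mu_\ell)/K$ is abelian, which gives (2).

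The extension $F'/F$ is Galois of $\ell$-power degree and unramified at $\mathfrak n$. So it changes neither $v(j_E)$ nor $q_v\bmod\ell$ at those primes. By Proposition \ref{prop:large}(4), the congruence condition in (3) holds and $T_\ell E$ is itself a minimal lift.

The Fitting ideal is contained in the characteristic ideal, so $\Fitt(\mathbf X^\Sigma)\subset(\mathbf L^\Sigma)$. Now specialize $\mathbf I$ at $g$ and project $\Gamma_{K'}$ onto $\Gamma$. By Lemma \ref{lem:control} and Shapiro's lemma, $\mathbf X^\Sigma$ specializes to $X(\Lambda[G])$, up to a finite extension of scalars. Fitting ideals commute with base change. So the image of $\mathbf L^\Sigma$ is non-zero, and it vanishes to order at most $\len X(\Lambda[G])$ at $T=0$.

This image is the product of an element interpolating $(K',1)$ with the Euler factors at the finite places $w\nmid\ell$ above $\Sigma$. At $T=0$ each Euler factor equals $L_w(E/K',1)^{-1}\neq0$. We conclude by Lemma \ref{lem:factor}.
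\end{proof}

\subsection{The converse theorem}

\begin{thm}\label{thm:converse}
Let $\ell$ be good, and let $p\equiv1\bmod\ell$ be a prime outside $\Sigma_0$ which splits in $k$. Suppose that $X(\chi)$ is finite for every non-trivial character $\chi$ modulo $p$ of $\ell$-power order. Then $L(E/F,\chi,1)\ne0$ for all these $\chi$.
\end{thm}

\begin{proof}
The prime $\ell$ is invertible in $\Lambda_{(T)}$. So $X(\Lambda[G])_{(T)}$ is a direct sum of components, indexed by the $\Q_\ell$-conjugacy classes of characters of $G$. By Lemma \ref{lem:control}, the trivial component is $X(\Lambda)_{(T)}$, and the reduction modulo $T$ of the $\chi$-component is $X(\chi)\otimes\Q_\ell$. For $\chi\neq1$ this reduction is zero, and so the component is zero by Nakayama's lemma. Therefore $\len X(\Lambda[G])=\len X(\Lambda)$.

Corollaries \ref{cor:lower} and \ref{cor:upper} now give
\[
\ord\cL_1+\sum_{\chi\ne1}\ord\cL_\chi\;\le\;\len X(\Lambda[G])\;=\;\len X(\Lambda)\;\le\;\ord\cL_1\;<\;\infty .
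\]
So $\cL_\chi$ does not vanish at the trivial character when $\chi\ne1$. By interpolation, $L(E/K,\chi,1)\neq0$. Finally, $L(E/K,\chi,s)$ is the product of $L(E/F,\chi,s)$ and its twist by the quadratic character of $k$, and both factors are entire.
\end{proof}

\section{$p$-adic $L$-functions}\label{sec:final}

We now let the auxiliary data vary and prove the theorems of the introduction.

First we remove the assumption on the degree. If $[F:\Q]$ is odd, put $F_1=F(\sqrt2)$. Then $E_{/F_1}$ is modular. It is not quaternionic, by the twisting argument of Section \ref{subsec:setting}. The function $L(E/F_1,\chi,s)$ is the product of $L(E/F,\chi,s)$ and an entire function, and ordinarity is unaffected by base change. So in proving Theorem \ref{thm:twists}, and in applying Corollary \ref{cor:frobenius}(2), we may assume that the degree is even.

\subsection{Twists of prime conductor}\label{subsec:density}

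\begin{proof}[Proof of Theorem \ref{thm:twists}]
Fix $\delta>0$. Let $Q$ be the product of the integers $D_FN_{F/\Q}(\mathfrak n)$ over the curves in $\mathscr E$. Choose distinct primes $r_1,\dots,r_t\equiv-1\bmod8Q$, where $2^{-t}<\delta$, and put $k_j=\Q(\sqrt{-r_j})$. Every pair $(E,k_j)$ is as in Section \ref{subsec:setting}. The primes which split in none of the $k_j$ have density $2^{-t}$.

By Lemma \ref{lem:good}, the primes $\ell$ which are good for all the pairs $(E,k_j)$ have positive density. So the sum of their reciprocals diverges. Let $C$ be the sum of the constants $C(E,k_j)$ of Theorem \ref{thm:selmer}. We can choose a finite set $\mathscr G$ of such primes with
\[
\sum_{\ell\in\mathscr G}\frac{C}{\ell^2}<\delta\qquad\text{and}\qquad\lambda:=\sum_{\ell\in\mathscr G}\frac1{\ell-1}>\max(2h,4/\delta).
\]
By Dirichlet's theorem, the conditions $p\equiv1\bmod\ell$ for $\ell\in\mathscr G$ are independent. The number of them satisfied by $p$ has mean $\lambda$ and variance at most $\lambda$. By Chebyshev's inequality, the primes satisfying fewer than $h$ of them have density at most $4/\lambda<\delta$.

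So, outside a set of upper density at most $3\delta$, a prime $p$ has three properties:
\begin{enumerate}
\item It splits in some $k_j$, and lies in none of the finitely many sets $\Sigma_0$ involved.
\item At least $h$ primes $\ell\in\mathscr G$ divide $p-1$.
\item It lies in none of the exceptional sets of Theorem \ref{thm:selmer}, for any $\ell\in\mathscr G$ and any pair $(E,k_j)$.
\end{enumerate}
For such a $p$, Theorem \ref{thm:converse} applies to each $E\in\mathscr E$ and each $\ell$ in (2). So $p$ satisfies the conclusion of Theorem \ref{thm:twists}. That conclusion does not involve $\delta$, and $\delta$ was arbitrary.
\end{proof}

\subsection{Non-vanishing}\label{subsec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:twists} and Corollary \ref{cor:frobenius}(2), the following holds for a set of odd primes $p$ of density one. The prime $p$ is unramified in $F$, the curve $E$ has good ordinary reduction above $p$, and there are at least $h$ non-trivial characters $\chi$ modulo $p$ of odd order with $L(E/F,\chi,1)\neq0$. Fix such a $p$ and $\chi$. The character $\chi$ is even.

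Let $\theta$ be a character of $p$-power order and conductor, possibly trivial. Then $(\chi\theta)\circ N_{F/\Q}$ is totally even, and it is ramified at every $v\mid p$. For non-critical $\alpha$, the interpolation formula of \cite[Theorem 1.1.2(d)]{BH} therefore reads
\begin{equation}\label{eqn:interpolation}
L_p(E,\alpha)(\chi\theta)=c(\alpha,\chi\theta)\cdot L(E/F,\chi\theta,1).
\end{equation}
Here $c(\alpha,\chi\theta)$ is a product of a non-zero constant, the inverse of a Gauss sum, and powers of the $q_v/\alpha_v$. In particular it is non-zero. Taking $\theta=1$ proves part a.

For part b, let $\alpha$ consist of the unit roots. This refinement has slope zero, so it is non-critical, and $L_p(E,\alpha)$ is bounded by \cite[Theorem 1.1.2(c)]{BH}. Let $\theta$ now run over all continuous $p$-adic characters of $1+p\Z_p$. Then $\theta\mapsto L_p(E,\alpha)(\chi\theta)$ is a bounded power series on the open unit disc, with coefficients in a finite extension of $\Q_p$. It is non-zero by part a. By the Weierstrass preparation theorem it has finitely many zeros, and part b follows from \eqref{eqn:interpolation}.
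\end{proof}

\end{document}
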